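\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,fullpage,parskip}
\usepackage[only,llbracket,rrbracket]{stmaryrd}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\bk}{\mathbf{k}}
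\newcommand{\be}{\mathbf{e}}
\newcommand{\vb}{{\overline{v}}}
\newcommand{\jb}{{\overline{\jmath}}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\JH}{JH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\diag}{diag}
\title{Breuil's Lattice Conjecture for $\GL_2$ over CM Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Breuil's lattice conjecture for cuspidal cohomological representations of $\GL_2$ over a CM field $F$, with no self-duality assumption. The types at $p$ are tame and generic, and the Hodge--Tate weights are small relative to $p$. The lattice cut out by integral cohomology is given by an explicit formula in the local Galois representation, and it is the same in every cohomological degree. The field $F$ contains an imaginary quadratic field, and $p$ is unramified in $F$ with any splitting behaviour. In particular the theorem covers the completed cohomology of Bianchi manifolds at inert primes.

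We need neither a Taylor--Wiles hypothesis nor the vanishing conjecture of Calegari and Geraghty. The main input is a local--global compatibility theorem for torsion classes that has no nilpotent ideal and uses no auxiliary places above $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Breuil's lattice conjecture}
The $p$-adic Langlands program predicts that the representation of $\GL_2(F_v)$ on a Hecke eigenspace in $p$-adic cohomology is determined by the Galois representation at $v$. The prediction is not restricted to Shimura varieties. One and the same local correspondence should appear in the cohomology of all arithmetic manifolds.

Breuil's lattice conjecture \cite{Bre} tests this prediction integrally. It says that the lattice which cohomology induces in a type of $\GL_2(\cO_{F_v})$ is a local invariant. Emerton, Gee and Savitt \cite{EGS} proved it for Shimura curves in the potentially Barsotti--Tate case, and Chan \cite{Chan} proved it for definite unitary groups in two variables in higher weights. For three variables see \cite{LLHLM20}. These results concern self-dual Galois representations. Their proofs use an exact patching functor, which exists because cohomology is concentrated in one degree.

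We remove the self-duality. Let $F$ be an imaginary CM field containing an imaginary quadratic field, let $F^+$ be its maximal totally real subfield, and let $p$ be unramified in $F$. Fix a place $\vb\mid p$ of $F^+$ and put $K_\vb=\prod_{v\mid\vb}\GL_2(\cO_{F_v})$. Let $X_K$ be the locally symmetric space of $\GL_2$ over $F$, of level maximal at $p$ and sufficiently small away from $p$. Let $\sigma=\sigma(\lambda,\tau)$ be a locally algebraic type of $K_\vb$, and let $Y$ be any locally algebraic integral coefficient system at the remaining places above $p$. Take a nonzero Hecke eigenclass
\[\phi\in H^q(X_K,\sigma^\vee\otimes Y)\]
belonging to a cuspidal automorphic representation with Galois representation $r$. We say that $\phi$ is \emph{integral on} a $K_\vb$-stable lattice $L\subset\sigma$ if it comes from $H^q(X_K,L^\vee\otimes Y)$. The lattice induced by cohomology is
\[\sigma^\circ(\phi)=\text{the sum of the lattices on which $\phi$ is integral}.\]

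Put $\rho_v=r(1)|_{G_{F_v}}$ and $\rho=(\rho_v)_{v\mid\vb}$. By \cite{AHTW}, $\rho$ has Hodge--Tate weights $\lambda$ and inertial type $\tau$. In the generic case, the deformation ring of this type is a power series ring over
\[\cO\llbracket x_j,y_j: j\in\cK\rrbracket/(x_jy_j-p)_{j\in\cK}\]
for a set $\cK$ of embeddings. The Serre weights $\kappa$ in $\overline\sigma$ have integer coordinates $\kappa_j$, and each is the cosocle of a lattice $\sigma_\kappa$. These facts are recalled in Sections \ref{s:rep} and \ref{s:gal}, and the $\sigma_\kappa$ are normalized in Section \ref{s:lat}.

\begin{theorem}[Theorem \ref{main}]\label{intro-main}
There is an absolute constant $C$ with the following property. Assume that
\begin{enumerate}[label=(\roman*)]
\item $\overline r$ is absolutely irreducible and decomposed generic;
\item the gaps between the Hodge--Tate weights $\lambda$ lie between $1$ and $\ell$;
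\item for $v\mid\vb$, the type $\tau_v$ is tame, and $\tau_v$ and $\rb_v$ are $C\ell$-generic.
\end{enumerate}
Then $\sigma^\circ(\phi)$ is homothetic to
\[\sum_{\kappa\in\JH(\overline\sigma)}\Bigl(\prod_{j\in\cK,\ \kappa_j\geq1}y_j(\rho)\Bigr)\sigma_\kappa .\]
In particular its homothety class depends only on the integral representation $\rho$. It is independent of the class $\phi$, the degree $q$, the tame level, the coefficients $Y$ and the field $F$.
\end{theorem}

This is the formula of \cite[Theorem 5.3.2]{Chan}, so self-dual and non-self-dual forms induce the same lattices. Examples come from modular elliptic curves over $F$ that have potentially good reduction above $\vb$, with semistability defect $3$, $4$ or $6$, when $p$ is large and (i) holds.

\begin{corollary}[Corollary \ref{completed}]
Let $F$ be imaginary quadratic, and keep the hypotheses above. For every embedding of $\sigma$ in the eigenspace of $r$ in completed cohomology $\wt H^1_\m[1/p]$, the lattice $\sigma\cap\wt H^1_\m$ is given by the formula of Theorem \ref{intro-main}.
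\end{corollary}

The closest results over CM fields that we know are those of Le and Le Hung on Serre weights \cite{LLH}, and of Ivan\v{c}i\'c on compatibility with the correspondence for $\GL_2(\Q_p)$ \cite{Iva}. We know of no earlier determination of these lattices outside the self-dual setting when $F_v\neq\Q_p$.

The theorem has two limits. It does not show that the whole Banach representation is local. Also, when $F^+\neq\Q$ it concerns ordinary cohomology, and we identify $\sigma^\circ(\phi)$ with a lattice in completed cohomology only if the lower degrees vanish.

\subsection{Local--global compatibility result}
The valuation of $y_j(\rho)$ measures how long $\rho\bmod\varpi^m$ stays on a certain union of components of the special fibre of the deformation ring. To detect it in cohomology we need a scheme-theoretic statement about torsion classes.

The theorems of \cite{ACC,CN,Hev} on torsion classes at $p$ hold modulo a nilpotent ideal of the Hecke algebra, and such an ideal loses exactly this valuation. They also require several places of $F^+$ above $p$, which excludes imaginary quadratic fields. We prove the following. Here $I(\alpha,\beta)$ is the Breuil--Pa\v{s}k\=unas representation with socle $\alpha$ and cosocle $\beta$, and $\theta$ is the system of Hecke eigenvalues of $r$.

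\begin{theorem}[Theorem \ref{lgc}]
Keep the hypotheses of Theorem \ref{intro-main}. Let $\alpha,\beta\in\JH(\overline\sigma)$ differ by at most $1$ in each coordinate, and assume $\alpha_j=\beta_j$. If $\theta\bmod\varpi^m$ factors through the Hecke algebra of $H^q(X_K,I(\alpha,\beta)^\vee\otimes Y)$, then $\rho\bmod\varpi^m$ lies on the reduced union of the components indexed by the modular weights $\kappa$ with $\kappa_j=\alpha_j$.
\end{theorem}

As in \cite{ACC}, we move cohomology classes to the middle degree of the boundary of the $U(2,2)$ Shimura variety, and we use the vanishing theorem of \cite{CS,Kos}. We add two observations.

First, middle degree cohomology is left exact in the coefficients. So a boundary class which dies after an \emph{injection} of coefficients is controlled by interior cohomology, with no error term. We shift degrees by cup product with tautological classes of the unipotent radical, and these classes die in the adjoint representation.

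Second, we need to control only the embedding $j$. We arrange that $\rho$ carries the two extreme Hodge--Tate weights of the four-dimensional representation at $j$, so that a height bound for the latter is sharp for $\rho$. The other embeddings are then free for shifting degrees, even if they belong to the same place.

\subsection{Lattices without patching}
For neighbouring lattices $pL\subset L'\subset L$, the argument of \cite[\S8]{EGS} proves two inclusions of patched modules, one involving $x_j$ and one involving $y_j$. The relation $x_jy_j=p$ turns both into equalities. In Section \ref{s:lat} we run this argument directly on eigenclasses. It then needs only the long exact sequence of cohomology. This is why the degree and the tame level are unrestricted, and why $r$ need not be patched.

\subsection{Notation}
Let $\F$ be a sufficiently large finite field, $\cO=W(\F)$ and $E=\cO[1/p]$. Types and deformation rings are defined over $E$ and $\cO$. Hecke eigenvalues lie in the ring of integers $\cO'$ of a finite extension $E'$, with uniformizer $\varpi$ and residue field $\F$. We extend scalars to $\cO'$ without comment. Lattices are always stable under the group at hand, and $(-)^\vee$ is the linear dual.

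The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, as in \cite{Chan} and opposite to \cite{ACC}. Complex conjugation is $c$. We put $d=[F^+:\Q]$ and $D=4d$.

Let $\cJ$ be the set of embeddings $F\hookrightarrow E$ inducing a place above $\vb$. It is stable under $j\mapsto jc$, and we write $\jb=j|_{F^+}$. If two places lie above $\vb$, then local Galois representations and inertial types are pairs, while representations of $K_\vb$ and deformation rings are tensor products. We put $\eta=(1,0)_{j\in\cJ}$ and $\sigma(\lambda,\tau)=\sigma(\tau)\otimes V(\lambda-\eta)$. We write $\Gamma$ for the reduction of $K_\vb$ modulo $p$.

Genericity is defined as in \cite[\S3.1]{Chan}. An integer is \emph{bounded} if its absolute value is at most an absolute constant times $\ell$. We put $N=C\ell$, and we take $C$ large compared with the finitely many such constants that occur. Genericity implies $p>2N$.

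\section{Representation theory results}\label{s:rep}

\subsection{Notation and background}
In Sections \ref{s:rep} and \ref{s:gal}, the data $\rb$, $\lambda$, $\tau$ satisfy (ii) and (iii) of Theorem \ref{intro-main}, and $\rb$ has a potentially crystalline lift of type $(\lambda,\tau)$.

Write $\rb^{\mathrm{ss}}|_I=\overline\tau(s,\mu)$ as in \cite[\S3.2]{Chan}, allowing a twist. Thus $\mu_j=(r_j+1+k_j,k_j)$ with $N<r_j+1<p-N$ and $0\leq k_j<p$. Using the extension graph, we identify a bounded vector $\kappa\in\Z^\cJ$ with the Serre weight
\[F\bigl(\mathfrak t_{\mu-\eta}(\textstyle\sum_j\operatorname{sgn}(s_j)\kappa_j\overline\eta_j)\bigr).\]
Let $\be_j$ be the basis vectors. Two weights are \emph{adjacent} if they differ by some $\pm\be_j$. A \emph{box} is a product of intervals of integers. A weight is \emph{between} $\alpha$ and $\beta$ if it lies in the smallest box containing them. Put $\ad_j=(\Sym^2\otimes\det^{-1})^{(j)}$.

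We also use tuples $\wt w=(\wt w_j)_{j\in\cJ}$ of matrices of the form
\begin{equation}\label{shapes}
\wt w_j=\begin{pmatrix}t^{a_j}&0\\0&t^{b_j}\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}0&t^{b_j}\\t^{a_j}&0\end{pmatrix},
\end{equation}
with $a_j,b_j$ bounded. Such a tuple defines a tame type $\tau_{\wt w}$ \cite[\S3.2]{Chan}. We index matrices by the embedding whose Hodge--Tate weights govern them. Our index $j$ is the index $f-1-j$ of \cite{Chan}, and our variable $t$ is called $v$ there.

\begin{proposition}\label{weights}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The set of Serre weights of $\rb$ is a box $W=\prod_jW_j$, with $W_j=\{0\}$ or $\{0,1\}$.
\item We have $\kappa\otimes\ad_j\cong(\kappa-2\be_j)\oplus\kappa\oplus(\kappa+2\be_j)$. If $\kappa\neq\kappa'$ are not adjacent, then $\Ext^1_\Gamma(\kappa,\kappa')=0$.
\item Suppose $|\alpha_j-\beta_j|\leq1$ for all $j$. At each $v\mid\vb$ there is a unique multiplicity free representation of $\GL_2(\cO_{F_v})$ with socle $\alpha_v$ and cosocle $\beta_v$. Their tensor product $I(\alpha,\beta)$ factors through $\Gamma$, and its constituents are the weights between $\alpha$ and $\beta$.
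\item Let $\lambda'$ be bounded with $\ell_j=\lambda'_{j,1}-\lambda'_{j,2}\geq1$, and suppose $a_j+b_j=\lambda'_{j,1}+\lambda'_{j,2}$ for all $j$. Then $\overline\sigma(\lambda',\tau_{\wt w})$ is multiplicity free, and its constituents form the box with sides
\[I_j=\pm\,[\,1-\ell_j-a_j+b_j,\ \ell_j-a_j+b_j\,].\]
The sign is $+$ if $\wt w_j$ is diagonal and $-$ otherwise.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) is \cite[Proposition 3.2.2]{Chan}. For (ii) see \cite[Lemma 2.4.6]{BHHMS} and the proof of \cite[Lemma 2.1.5]{Chan}. Part (iii) is \cite[Corollaries 3.12 and 4.11]{BP} together with \cite[Theorem 2.2.1]{Chan}. For (iv) see \cite[Proposition 3.1.1]{Chan} and the proof of \cite[Lemma 3.2.4]{Chan}.
\end{proof}

In (iv), the right endpoint of $I_j$ runs through the even integers for diagonal $\wt w_j$, and through the odd integers otherwise. So every bounded box whose sides have $2\ell_j$ elements occurs.

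The next proposition collects the facts about lattices that we need.

\begin{proposition}[{\cite[\S5.1 and Lemma 3.2.7]{Chan}, \cite[\S4.1]{EGS}}]\label{lattices}
The reduction of $\sigma=\sigma(\lambda,\tau)$ is multiplicity free. Its constituents form a box $B$ which meets $W$, and whose sides have at most $2\ell$ elements.
\begin{enumerate}[label=(\roman*)]
\item For $\kappa\in B$ there is a lattice $\sigma_\kappa$ with cosocle $\kappa$, unique up to homothety. Every $\cO'$-lattice is a sum of multiples of the $\sigma_\kappa$.
\item If $\beta$ is between $\alpha$ and $\kappa$, then $\alpha$ occurs in the subrepresentation of $\overline\sigma_\kappa$ with cosocle $\beta$. Equivalently, the composite of saturated inclusions $\sigma_\alpha\subset\sigma_\beta\subset\sigma_\kappa$ is saturated.
\item Let $\kappa,\kappa'$ be adjacent and let $\sigma_\kappa\subset\sigma_{\kappa'}$ be saturated. Then $p\sigma_{\kappa'}\subset\sigma_\kappa$ is a saturated inclusion. The constituents of $\sigma_{\kappa'}/\sigma_\kappa$ form the box $B(\kappa,\kappa')$ of weights in $B$ that are closer to $\kappa'$ than to $\kappa$.
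\end{enumerate}
\end{proposition}

Here an inclusion $L'\subset L$ of $\cO$-lattices is called saturated if $L'\not\subset pL$.

\subsection{Auxiliary types}

\begin{lemma}\label{cut}
In the situation of Proposition \ref{lattices}(iii), suppose that $B(\kappa,\kappa')\cap W$ is not empty. Then $\sigma_{\kappa'}/\sigma_\kappa$ has a subquotient of the form $I(\alpha,\beta)$ whose set of constituents is $B(\kappa,\kappa')\cap W$.
\end{lemma}
\begin{proof}
We may work at one place at a time. The intersection is a box whose sides have at most two elements. Let $\beta$ be its vertex nearest to $\kappa'$, and let $\alpha$ be the opposite vertex. Then $\beta$ is between $\alpha$ and $\kappa'$. So $\alpha$ occurs in the subrepresentation of $\sigma_{\kappa'}/\sigma_\kappa$ with cosocle $\beta$. The quotient of that subrepresentation with socle $\alpha$ is $I(\alpha,\beta)$, by Proposition \ref{weights}(iii).
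\end{proof}

For $j\in\cJ$ put
\[\Sigma_j=(\Sym^2\cO^2)^{(j)}\otimes{\det}^{(jc)}.\]
Then $\Sigma_j^\vee$ is a lattice in $V(\lambda'-\eta)$, where $\lambda'_j=(1,-2)$, $\lambda'_{jc}=(0,-1)$, and $\lambda'_i=(1,0)$ for all other $i$.

\begin{definition}
An \emph{auxiliary type for $j$} is a type $\tau'=\tau_{\wt w}$ as in Proposition \ref{weights}(iv) for this $\lambda'$, such that the box $\prod_iI_i=\JH(\overline\sigma(\tau')\otimes\Sigma_j^\vee)$ meets $B$. We call $I_j$ its \emph{long side}.
\end{definition}

The long side has six elements and the other sides have two. Note that $a_j+b_j=-1$.

\begin{lemma}\label{translate}
Let $\alpha,\beta\in B$ be as in Proposition \ref{weights}(iii), with $\alpha_j=\beta_j=n$. Let $I_j$ be either $[n,n+5]$ or $[n-5,n]$. There are an auxiliary type $\tau'$ for $j$ with long side $I_j$, and a quotient $V$ of a lattice in $\sigma(\tau')$, such that $pV=0$ and $I(\alpha,\beta)$ is a direct summand of $V\otimes\Sigma_j^\vee$.
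\end{lemma}
\begin{proof}
We treat $I_j=[n,n+5]$. For the other case, replace $\be_j$ by $-\be_j$. Choose $\tau'$ so that $I_i$ contains $\alpha_i$ and $\beta_i$ for each $i\neq j$.

Write $\Sigma_j^\vee=\ad_j\otimes\chi$ with $\chi$ a character. The constituents of $\overline\sigma(\tau')\otimes\chi$ form the box with sides $I_i$ for $i\neq j$, and side $\{n+2,n+3\}$ at $j$. This box contains $\alpha+2\be_j$ and $\beta+2\be_j$. Take the lattice with the appropriate irreducible cosocle, and then the quotient of its reduction with the appropriate irreducible socle. This gives $V$ with $V\otimes\chi\cong I(\alpha+2\be_j,\beta+2\be_j)$.

It remains to work at the place induced by $j$. The constituents of $V\otimes\Sigma_j^\vee$ have $j$th coordinate $n$, $n+2$ or $n+4$. By Proposition \ref{weights}(ii), those with coordinate $n$ make up a multiplicity free direct summand $V_0$. For a weight $\delta$ with $\delta_j=n$ we have
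\[\Hom(\delta,V_0)=\Hom(\delta\otimes\ad_j,V\otimes\chi)=\Hom(\delta+2\be_j,V\otimes\chi).\]
Hence $V_0$ has socle $\alpha$. In the same way it has cosocle $\beta$. So $V_0\cong I(\alpha,\beta)$.
\end{proof}

\section{Galois deformation rings}\label{s:gal}

\subsection{The special fibre}
Let $R$ be the framed deformation ring of $\rb$ over $\cO$. For $\kappa\in W$, let $\mathfrak p_\kappa\subset R$ be the ideal of the special fibre of the crystalline deformation ring of weight $\kappa$. We say that a lift of $\rb$ \emph{lies on} a subset $Z\subset W$ if it factors through $R/\bigcap_{\kappa\in Z}\mathfrak p_\kappa$. For a lift to a nonzero ring, this forces $Z$ to be nonempty.

Let $\cK$ be the set of $j$ for which the $j$th side of $B\cap W$ is $\{0,1\}$.

\begin{proposition}[{\cite[Corollary 3.3.19]{Chan}}]\label{ring}
The potentially crystalline deformation ring $R^{\lambda,\tau}_{\rb}$ is a power series ring over $\cO\llbracket x_j,y_j:j\in\cK\rrbracket/(x_jy_j-p)_{j\in\cK}$. Its reduction modulo $p$ is $R/\bigcap_{\kappa\in B\cap W}\mathfrak p_\kappa$. The component indexed by $\kappa$ is cut out by the $x_j$ with $\kappa_j=0$ and the $y_j$ with $\kappa_j=1$.
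\end{proposition}

We also need the universal $\varphi$-module over the special fibre.

\begin{proposition}\label{family}
Let $\rho_A$ be a lift of $\rb$ to an Artinian local $\F$-algebra $A$ which lies on $W$. Its \'etale $\varphi$-module has partial Frobenius matrices $M_j\dot s_j^{-1}t^{\mu_j}$, where
\[M_j=\begin{pmatrix}*&\xi_jt^{-1}\\ \zeta_j&*\end{pmatrix},\qquad \xi_j,\zeta_j\in A,\quad\xi_j\zeta_j=0,\]
and each $*$ denotes a unit of $A$. If $W_j=\{0\}$, then $\zeta_j$ is a unit. The lift $\rho_A$ lies on a nonempty box $\prod_jZ_j\subset W$ if and only if $\xi_j=0$ whenever $Z_j=\{0\}$, and $\zeta_j=0$ whenever $Z_j=\{1\}$.
\end{proposition}
\begin{proof}
Take $\wt w_j=\bigl(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\bigr)$ for all $j$. Then $\JH(\overline\sigma(\tau_{\wt w}))=\{0,1\}^\cJ$ contains $W$, so $\rho_A$ is a point of $R^{\eta,\tau_{\wt w}}_{\rb}/p$. By \cite[Theorem 3.3.18 and Table 2]{Chan} in weight $\eta$, its Kisin module has matrices $\bigl(\begin{smallmatrix}\xi_j&*\\ *t&\zeta_j\end{smallmatrix}\bigr)=M_j\wt w_j$, and the components are labelled as stated. See also \cite[\S3]{Le}.
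\end{proof}

\subsection{Kisin modules}
From now on we assume the following condition. It will be arranged by a twist in Lemma \ref{twist}.
\begin{equation}\label{T}
\text{For all $j\in\cJ$ and $a,b\in\{1,2\}$, the distance from $\mu_{j,a}+\mu_{jc,b}$ to $p\Z$ exceeds $N/5$.}
\end{equation}
Fix $j\in\cJ$ and an auxiliary type $\tau'=\tau_{\wt w}$ for $j$. Let $v$ be the place induced by $j$. Put $f=[F_v:\Q_p]$ and $e=p^{2f}-1$, and let
\[\wt\tau=\tau'_v\oplus(\tau'_{v^c})^{c,\vee}.\]
This is a sum of four characters of inertia, of order dividing $e$.

\begin{lemma}\label{separated}
Let $\chi$ be the ratio of two of these four characters, and let $\omega$ be a fundamental character of niveau $2f$. If $\chi=\omega^n$, then $|n|/e>N/(10p)$. In particular the four characters are distinct.
\end{lemma}
\begin{proof}
By the definition of $\tau_{\wt w}$, we can write $\chi=\prod_i\omega_i^{c_i}$, the product being over the $2f$ fundamental characters. Each $c_i$ differs by a bounded amount from a number of the form $\pm(\mu_{j',1}-\mu_{j',2})$ or $\pm(\mu_{j',a}+\mu_{j'c,b})$. Hence $|c_i|\leq5p$, and the distance from $c_i$ to $p\Z$ exceeds $N/6$.

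Modulo $\Z$ we have $n/e=\sum_{k\geq1}c_{i(k)}p^{-k}$ for a periodic sequence $i(k)$. The first term has distance more than $N/(6p)$ from $\Z$. The other terms contribute at most $5/(p-1)$.
\end{proof}

Let $k'=\F_{p^{2f}}$ and $F'=W(k')[1/p]((-p)^{1/e})$. To a finite representation $V$ of $G_{F_v}$ over $\F$ one attaches an \'etale $\varphi$-module $\mathcal M(V)$ over $(k'\otimes\F)(\!(u)\!)$, with descent data from $F'$ to $F_v$. This functor is exact and contravariant, and $t=u^e$. The module is a sum of components $\mathcal M(V)_i$, for $i\in\Z/2f\Z$, which $\varphi$ permutes cyclically. Each component belongs to an embedding of $F_v$.

Let $\fM\subset\mathcal M(V)$ be a $(k'\otimes\F)\llbracket u\rrbracket$-lattice stable under the descent data, and let $\fM^\varphi$ be the span of $\varphi(\fM)$. We say that $\fM$ has \emph{height in $[a,b]$} at an embedding if
\[t^b\fM_i\subset\fM^\varphi_i\subset t^a\fM_i\]
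for the components $i$ belonging to that embedding. The \emph{characters} of $\fM$ are the inverses of the characters of inertia on $\fM/u\fM$. We use two standard facts; see \cite{Kis}, \cite[\S5]{CL} and \cite[\S5]{LLHLM23}.

\begin{enumerate}[label=(K\arabic*)]
\item Let $T$ be an $\cO$-lattice in a representation of $G_{F_v}$ that becomes crystalline over $F'$. Then $\mathcal M(T/p)$ contains a lattice whose characters are those of the inertial type. At each embedding, its height lies in any interval containing the Hodge--Tate weights.
\item Suppose that the \'etale $\varphi$-module of $\rho_A$ has matrices $M_{j'}\dot s_{j'}^{-1}t^{\mu_{j'}}$. Then the matrices $M_{j'}\wt w_{j'}$ define a Kisin module of type $\tau_{\wt w}$, possibly with poles, which is a lattice in $\mathcal M(\rho_{A,v})$. Its height at $j'$ is in $[a,b]$ if and only if $t^{-a}M_{j'}\wt w_{j'}$ and $t^b(M_{j'}\wt w_{j'})^{-1}$ are integral and upper triangular modulo $t$.
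\end{enumerate}

\begin{definition}
A finite $\cO[G_{F_v}]$-module is \emph{$\tau'$-bounded} if it is a quotient of a lattice in a potentially crystalline representation with the following properties. Its inertial type is a sum of characters occurring in $\wt\tau$. Its Hodge--Tate weights lie in $[-2,1]$ at $j$, and in $[-6,5]$ at the other embeddings.
\end{definition}

\begin{proposition}\label{local}
Let $\rho_A$ be as in Proposition \ref{family}. If $\rho_{A,v}$ is $\tau'$-bounded, then $\rho_A$ lies on $\{\kappa\in W:\kappa_j\in I_j\}$, where $I_j$ is the long side of $\tau'$.
\end{proposition}
\begin{proof}
Let $\fM\subset\mathcal M(\rho_{A,v})$ be the lattice given by (K2). A surjection $T\to\rho_{A,v}$ embeds $\mathcal M(\rho_{A,v})$ in $\mathcal M(T/p)$. Let $\fN$ be its intersection with the lattice of (K1). This is a saturated submodule of that lattice, so its characters occur in $\wt\tau$. Since $\varphi$ is flat on $\F\llbracket u\rrbracket$, the operation $(-)^\varphi$ commutes with the intersection. So $\fN$ has height in $[-2,1]$ at $j$. Both $\fM$ and $\fN$ have height in $[-h,h]$ at every embedding, for some bounded $h$.

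We show that $\fM=\fN$, by a variant of the usual proof that generic Kisin varieties are trivial \cite[\S5.4]{LLHLM23}. Let $n_i$ be the largest integer with $\fM_i\subset u^{n_i}\fN_i$. The height bounds give $|n_{i+1}-pn_i|\leq2he$. Applying this where $|n_i|$ is largest, we get $|n_i|\leq 2he/(p-1)$ for all $i$. The map
\[\fM_i/u\fM_i\longrightarrow u^{n_i}\fN_i/u^{n_i+1}\fN_i\]
is nonzero and commutes with inertia. So the $n_i$th power of a fundamental character is either trivial or a ratio as in Lemma \ref{separated}. That lemma excludes the second case. Hence $e\mid n_i$, so $n_i=0$ and $\fM\subset\fN$. The same argument gives the reverse inclusion.

It follows that $t^2M_j\wt w_j$ is integral and upper triangular modulo $t$. Write $(a,b)=(a_j,b_j)$, so that $a+b=-1$. In the two cases of \eqref{shapes} we have
\[M_j\wt w_j=\begin{pmatrix}*t^a&\xi_jt^{b-1}\\ \zeta_jt^a&*t^b\end{pmatrix}\qquad\text{and}\qquad M_j\wt w_j=\begin{pmatrix}\xi_jt^{a-1}&*t^b\\ *t^a&\zeta_jt^b\end{pmatrix}.\]
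The unit entries force $a,b\geq-2$ in the first case, and $a\geq-1$, $b\geq-2$ in the second. Seven possibilities remain, and Proposition \ref{weights}(iv) gives their long sides.
\[\begin{array}{c|cccc|ccc}
&\multicolumn{4}{c|}{\text{diagonal}}&\multicolumn{3}{c}{\text{antidiagonal}}\\
(a,b)&(1,-2)&(0,-1)&(-1,0)&(-2,1)&(1,-2)&(0,-1)&(-1,0)\\ \hline
I_j&[-5,0]&[-3,2]&[-1,4]&[1,6]&[0,5]&[-2,3]&[-4,1]
\end{array}\]
In the first column, integrality forces $\xi_j=0$. In the fourth, triangularity forces $\zeta_j=0$. In the other five, $I_j$ contains $\{0,1\}$. In each case Proposition \ref{family} gives the result.
\end{proof}

\section{Torsion classes}\label{s:tors}

\subsection{Global setup}
Let $K=\prod_{\mathfrak q}K_{\mathfrak q}\subset\GL_2(\widehat\cO_F)$ be an open subgroup with $K_p=\GL_2(\cO_F\otimes\Z_p)=K_\vb\times K_p^\vb$. We assume that $K$ is \emph{sufficiently small}, meaning that it is trivial modulo some odd prime. The space $X_K$ of \cite[\S2.2]{ACC} is then a manifold of dimension $D-1$ with no compact component. Let $Y$ be a finite free $\cO'$-module with a locally algebraic action of $K_p^\vb$.

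Let $S$ be a finite set of rational primes containing $p$ and the primes at which $F$ or $K$ is ramified. Let $\T$ be the Hecke algebra over $\cO$ away from $S$. Let $\theta:\T\to\cO'$ be the eigensystem of a regular algebraic cuspidal representation, let $\m$ be its maximal ideal, and let $r:G_F\to\GL_2(\cO')$ be its Galois representation \cite{HLTT,Sch}. Fix a nonzero $\theta$-eigenclass $\phi\in H^q(X_K,\sigma^\vee\otimes Y)$. We assume the hypotheses of Theorem \ref{intro-main}.

Recall that $\overline r$ is \emph{decomposed generic} if there is a prime $p_0\neq p$, split completely in $F$, above which $\overline r$ is unramified and no two Frobenius eigenvalues have ratio $p_0$. By Chebotarev's theorem we may take $p_0\notin S$.

By the main theorem of \cite{AHTW}, $\rho$ is de Rham with Hodge--Tate weights $\lambda$ and inertial type $\tau$. It is potentially crystalline because $\tau_v$ is not scalar. So $\rho$ is an $\cO'$-point of $R^{\lambda,\tau}_{\rb}$.

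Since $\overline r$ is absolutely irreducible, $H^0(X_K,-)_\m$ vanishes, and rational cohomology at $\m$ is cuspidal \cite[\S2.4]{ACC}. This has two consequences. First, $d\leq q\leq3d-1$. Second, for every lattice $L$ in a finite-dimensional smooth representation of $K_p$,
\begin{equation}\label{torsion}
H^*(X_K,L\otimes\Sigma_j)_\m\text{ is a torsion module.}
\end{equation}
Indeed, the weight of a cuspidal representation has the same gap at $j$ and at $jc$, and $\Sigma_j$ does not.

\begin{lemma}\label{twist}
In proving Theorems \ref{lgc} and \ref{main}, we may assume that \eqref{T} holds and that the reduction of $r\oplus r^{c,\vee}\varepsilon^{-3}$ is decomposed generic. The two summands then have non-isomorphic reductions.
\end{lemma}
\begin{proof}
There are finite order Hecke characters $\psi$ of $F$ with prescribed finite order components at finitely many places \cite[Lemma 4.1.1]{CHT}. If these components have order prime to $p$, we may take $\psi$ of order prime to $p$.

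Tame components above $\vb$ allow us to give the integers $k_j$ any values. For each pair $\{j,jc\}$, condition \eqref{T} excludes at most $4(2N/5+1)<p$ residues of $k_j+k_{jc}$. So \eqref{T} can be met. Above $p_0$ we take $\psi$ unramified, with values avoiding the finitely many ratios that genericity forbids. At the other places above $p$ we take it trivial. We enlarge $\F$ and $S$ as needed.

Replace $K$ by the subgroup on which all components of $\psi\circ\det$ away from $p$ are trivial. It has index prime to $p$. So pullback of cohomology is split injective, naturally in the coefficients, and it preserves $\sigma^\circ(\phi)$. Multiplication by $\psi\circ\det$ now twists $r$, $\sigma$ and all lattices and Serre weights at once. Both theorems are invariant under this operation.

For the last claim, apply the estimate in the proof of Lemma \ref{separated} to the ratio of inertial characters of the two reductions.
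\end{proof}

\subsection{The unitary group}
Let $\wt G$ be the quasi-split unitary group $U(2,2)$ over $F^+$, and let $P=N_P\rtimes G$ be its Siegel parabolic. As in \cite[\S2.2]{ACC}, the lower right block identifies $G$ with $\GL_2$ over $F$.

We choose a neat level $\wt K$, hyperspecial outside $S$, such that $\wt K\cap P=(\wt K\cap N_P)\rtimes K$. At $\vb$ we take the elements that lie in $P$ modulo $p$. At the other places above $p$ we take those that lie in $P$ modulo a large power of $p$. A given finite-dimensional smooth representation of $\Gamma\times K_p^\vb$ can then be inflated to $\wt K_p$.

Let $\wt X$ be the locally symmetric space of level $\wt K$. It has complex dimension $D$. Let $\partial\wt X$ be its Borel--Serre boundary. Let $\mathcal S:\wt\T\to\T$ be the unnormalized Satake map, and put $\wt\m=\mathcal S^{-1}(\m)$. The eigensystem $\theta\circ\mathcal S$ belongs to $r\oplus r^{c,\vee}\varepsilon^{-3}$. \emph{In the rest of Section \ref{s:tors}, all cohomology is localized at $\m$ or $\wt\m$.}

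We use the following two theorems, for any finitely generated $\cO$-module $M$ with a continuous action of $\wt K_p$. Both reduce to constant coefficients by shrinking the level at $p$.
\begin{enumerate}[label=(U\arabic*)]
\item We have $H^i(\wt X,M)=0$ for $i<D$, and $H^i_c(\wt X,M)=0$ for $i>D$ (\cite[Theorem 1.1]{CS}, \cite[Theorem 1.3]{Kos}).
\item Only the Siegel stratum contributes to $H^*(\partial\wt X,M)$ \cite[Theorem 2.4.2]{ACC}.
\end{enumerate}

By (U1), the functor $H^D(\wt X,-)$ is left exact and takes lattices to torsion-free modules. The functor $H^D_c(\wt X,-)$ is right exact, and $H^D(\wt X,M)\to H^D(\partial\wt X,M)$ is surjective. We write $H^D_!(\wt X,M)$ for the kernel of the last map.

Let $X^P$ be the locally symmetric space of $P$ of level $\wt K\cap P$. It is open and closed in the Siegel stratum. By (U2), $H^*(X^P,M)$ is a $\wt\T$-stable direct summand of $H^*(\partial\wt X,M)$, naturally in $M$. The projection $\pi:X^P\to X_K$ is a bundle of tori of dimension $D$, and $T\circ\pi^*=\pi^*\circ\mathcal S(T)$ for $T\in\wt\T$ (\cite[\S3]{NT}, \cite[\S2.4]{ACC}).

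For an embedding $\iota:F^+\hookrightarrow E$, let $\fn_\iota\subset\fg_\iota\cong\mathfrak{gl}_4(\cO)$ be the $\iota$-components of the Lie algebras of $N_P$ and $\wt G$. As a representation of $K_p$, the dual $\fn_\jb^\vee$ is the tensor product of the standard representations at $j$ and $jc$. Hence
\[\Lambda^2\fn_\jb^\vee=\Sigma_j\oplus\Sigma_{jc}.\]
For a tuple $\bk=(k_\iota)$ with $0\leq k_\iota\leq4$, put $|\bk|=\sum k_\iota$ and $\fn^{\otimes\bk}=\bigotimes_\iota\fn_\iota^{\otimes k_\iota}$. Define $\fg^{\otimes\bk}$ and $\Lambda^\bk\fn$ in the same way.

Now fix $j\in\cJ$, the place $v$ that it induces, and an auxiliary type $\tau'$ for $j$. Fix also a finite-dimensional smooth representation $\Theta$ of $K_p$ over $E$ whose restriction to $K_\vb$ is a sum of copies of $\sigma(\tau')^\vee$. For $\bk$ with $k_\jb=0$, put
\[\fa_\bk=\Ann_{\wt\T}H^D_!(\wt X,\Theta\otimes\fg^{\otimes\bk}).\]

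\begin{lemma}\label{interior}
If $M$ is a quotient of a lattice $\wt L$ in $\Theta\otimes\fg^{\otimes\bk}$, then $\fa_\bk$ kills $H^D_!(\wt X,M)$.
\end{lemma}
\begin{proof}
The module $H^D_!(\wt X,\wt L)$ is torsion free, so $\fa_\bk$ kills it. It surjects onto $H^D_!(\wt X,M)$ because $H^D_c$ is right exact.
\end{proof}

\begin{lemma}\label{galois}
If $\theta(\mathcal S(\fa_\bk))\subset\varpi^m\cO'$ with $m\geq1$, then $\rho_v\bmod\varpi^m$ is $\tau'$-bounded.
\end{lemma}
\begin{proof}
Interior cohomology is a subquotient of the cohomology of the discrete spectrum. So $\mathbf T=\wt\T/\fa_\bk$ is reduced and finite flat over $\cO$, and each of its $\overline E$-points comes from a discrete automorphic representation $\Pi$ of $\wt G$.

By \cite{Mok}, $\Pi$ has an Arthur parameter. It is built from conjugate self-dual cuspidal representations that are regular algebraic up to twist. Their Galois representations satisfy local--global compatibility at $p$ \cite{Car}. Summing them gives a four-dimensional representation $r_\Pi$, whose semisimplified reduction is that of $r\oplus r^{c,\vee}\varepsilon^{-3}$. This reduction is decomposed generic, so the parameter is trivial on Arthur's $\mathrm{SL}_2$.

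The representation $\fg^{\otimes\bk}$ is trivial at $\jb$, and all its weights have entries in $[-4,4]$. So $r_\Pi(1)$ has Hodge--Tate weights $\{-2,-1,0,1\}$ at $j$, and weights in $[-6,5]$ at the other embeddings.

The component $\Pi_\vb$ contains the inflation of $\sigma(\tau')$ to the Siegel parahoric. By \cite[Proposition 6.7]{MP}, its Jacquet module for $P$ contains $\sigma(\tau')$. So $\Pi_\vb$ is a constituent of the parabolic induction of a representation of $G(F^+_\vb)$ of inertial type $\tau'$. Semisimplified parameters are compatible with parabolic induction (see \cite{Moe} when $\vb$ is inert). Hence $r_\Pi$ has inertial type $\wt\tau$ at $v$. The four characters of $\wt\tau$ are distinct, so $r_\Pi$ is potentially crystalline at $v$.

Let $\wt\rho=\prod_\Pi r_\Pi(1)$, the product being over the $\overline E$-points of $\mathbf T$. Its trace takes values in $\mathbf T$. Let $T$ be the image of $\mathbf T[G_F]$ under $\wt\rho$. With $G_{F_v}$ acting by left multiplication, $T$ is a lattice in a representation of the kind required in the definition of $\tau'$-bounded.

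Put $A=\cO'/\varpi^m$, and let $\rho_1$ and $\rho_2$ be the reductions to $A$ of $r\varepsilon$ and $r^{c,\vee}\varepsilon^{-2}$. By hypothesis there is a map $\mathbf T\to A$ taking $\tr\wt\rho$ to $\tr\rho_1+\tr\rho_2$. We conclude as in \cite[\S1.5]{BC}. If $x\in\mathbf T[G_F]$ maps to zero in $T$, then
\[\tr\rho_1(xg)+\tr\rho_2(xg)=0\quad\text{for all }g\in G_F.\]
The residual representations of $\rho_1$ and $\rho_2$ are absolutely irreducible and distinct. So $A[G_F]$ surjects onto $M_2(A)\times M_2(A)$, and therefore $\rho_1(x)=0$. Thus $\rho_1$ is a finite $T$-module, and so it is a quotient of a power of $T$.
\end{proof}

\begin{remark}
The results on which \cite{Mok} was originally conditional are the subject of \cite{AGIKMS} and \cite{HD}.
\end{remark}

\subsection{Degree shifting}
Write the elements of $\wt K_p\cap P$ as $ng$, with $n\in N_P$ and $g\in K_p$. The map sending $ng$ to the $\iota$-component of $n$ is a cocycle with values in $\fn_\iota$. It defines a class
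\[\gamma_\iota\in H^1(X^P,\fn_\iota)\]
in unlocalized cohomology. Hecke correspondences away from $S$ preserve the tower at $p$. So the two pullbacks of $\gamma_\iota$ along such a correspondence agree, and cup product with $\gamma_\iota$ commutes with $\wt\T$.

Let $z=\diag(1,1,0,0)\in\fg_\iota$, and put $\fn_\iota^+=\fn_\iota\oplus\cO z$. This submodule is stable under $P$, and our cocycle is the coboundary of $-z$. Hence
\begin{equation}\label{dies}
\gamma_\iota\text{ maps to zero in }H^1(X^P,\fn_\iota^+).
\end{equation}

Let $M$ be a finitely generated $\cO$-module with a continuous action of $K_p$, and let $k_\jb=0$. Pull back by $\pi$, take the cup product with $\gamma_\jb\cup\gamma_\jb$, and contract using $\Sigma_j\subset\Lambda^2\fn_\jb^\vee$. Then take the cup product with $k_\iota$ copies of each $\gamma_\iota$. This defines a $\wt\T$-linear map
\[\Psi_\bk:H^i(X_K,M\otimes\Sigma_j)\longrightarrow H^{i+2+|\bk|}(X^P,M\otimes\fn^{\otimes\bk}).\]

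\begin{lemma}\label{injective}
The map $\Psi_\bk$ is injective.
\end{lemma}
\begin{proof}
For a $K_p$-module $M'$, cup product with the classes $\gamma_\iota$ followed by contraction gives a map
\[\bigoplus_{\bk'}M'\otimes(\Lambda^{\bk'}\fn)^\vee[-|\bk'|]\longrightarrow R\pi_*M',\]
where $\bk'$ runs over all tuples. On the cohomology of a fibre, which is a torus, the summand $\bk'$ maps by $\pm\prod_\iota k'_\iota!$ times the standard identification. Since $p\geq5$, the map is a quasi-isomorphism.

Take $M'=M\otimes\Lambda^\bk\fn$. Follow $\Psi_\bk$ by the projection $\fn^{\otimes\bk}\to\Lambda^\bk\fn$. Under the decomposition just obtained, the composite lands in a single summand. Up to sign it is induced by the map of coefficients
\[M\otimes\Sigma_j\longrightarrow M\otimes\Lambda^2\fn_\jb^\vee\otimes\End(\Lambda^\bk\fn),\qquad x\longmapsto x\otimes\mathrm{id}.\]
The rank of $\Lambda^\bk\fn$ is a product of the numbers $1$, $4$ and $6$, so it is prime to $p$. Hence this map is split injective.
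\end{proof}

\begin{definition}
For $m\geq1$, we say that $\theta$ \emph{occurs modulo $\varpi^m$} in a $\T$-module $H$ if $\theta(\Ann_\T H)\subset\varpi^m\cO'$.
\end{definition}

\begin{proposition}\label{shift}
Let $L'\subset L$ be lattices in $\Theta$ such that $U=L/L'$ is killed by $p$. Suppose that $\theta$ occurs modulo $\varpi^m$ in $H^i(X_K,U\otimes\Sigma_j)$. If $i=1$ and $d>1$, assume $m=1$. Then $\rho_v\bmod\varpi^m$ is $\tau'$-bounded.
\end{proposition}
\begin{proof}
The cohomology of $X_K$ vanishes unless $1\leq i\leq D-2$. By Lemma \ref{galois}, it suffices to show that $\theta$ occurs modulo $\varpi^m$ in a module killed by some $\mathcal S(\fa_\bk)$.

\emph{Case 1: $2\leq i\leq D-3$.} Here $1\leq D-2-i\leq4(d-1)$. So we can choose $\bk$ with $k_\jb=0$ and $|\bk|=D-2-i$, and an embedding $\iota$ with $k_\iota>0$. Put $M=U\otimes\fn^{\otimes\bk}$. Let $M^+$ be obtained from $M$ by replacing one factor $\fn_\iota$ with $\fn_\iota^+$. Since $pU=0$ and $\wt K_p$ lies in $P$ modulo $p$, we have inclusions of $\wt K_p$-modules
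\[M\subset M^+\subset U\otimes\fg^{\otimes\bk}.\]
In particular $M^+$ is a quotient of a lattice in $\Theta\otimes\fg^{\otimes\bk}$.

Let $a\in H^i(X_K,U\otimes\Sigma_j)$. View $\Psi_\bk(a)$ in $H^D(\partial\wt X,M)$, and lift it to a class $b\in H^D(\wt X,M)$. By \eqref{dies}, the image of $b$ in $H^D(\wt X,M^+)$ vanishes on the boundary. So $\fa_\bk$ kills this image, by Lemma \ref{interior}. The map $H^D(\wt X,M)\to H^D(\wt X,M^+)$ is injective, so $\fa_\bk$ kills $b$, and hence $\Psi_\bk(a)$. By Lemma \ref{injective}, $\mathcal S(\fa_\bk)$ kills $a$.

\emph{Case 2: $i=D-2$.} Since $H^{D-1}(X_K,-)=0$, our module is a quotient of $H^{D-2}(X_K,L\otimes\Sigma_j)$. We show that $\mathcal S(\fa_0)$ kills the latter, for any lattice $L$ in $\Theta$.

A class $a$ in it is torsion, by \eqref{torsion}. Lift $\Psi_0(a)$ to a class $b\in H^D(\wt X,L)$. Then some $p^nb$ vanishes on the boundary, and so is killed by $\fa_0$. As $H^D(\wt X,L)$ is torsion free, $\fa_0$ kills $b$. We conclude as in Case 1.

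\emph{Case 3: $i=1$.} Multiplication by $p$ embeds $U$ in $L'/p$. Since $H^0(X_K,-)=0$, the module $H^1(X_K,L'\otimes\Sigma_j)$ is torsion free, and so it vanishes by \eqref{torsion}. We obtain injections
\[H^1(X_K,U\otimes\Sigma_j)\hookrightarrow H^1(X_K,L'/p\otimes\Sigma_j)\hookrightarrow H^2(X_K,L'\otimes\Sigma_j).\]
If $d=1$, the last module was treated in Case 2. If $d>1$, then $m=1$. The last module is nonzero, so $H^2(X_K,L'/p\otimes\Sigma_j)\neq0$. Thus $\theta$ occurs there modulo $\varpi$, and Case 1 applies.
\end{proof}

\subsection{Local--global compatibility}

\begin{theorem}\label{lgc}
Let $\alpha,\beta\in B$ be as in Proposition \ref{weights}(iii), with $\alpha_j=\beta_j=n$. Suppose that $\theta$ occurs modulo $\varpi^m$ in $H^i(X_K,I(\alpha,\beta)^\vee\otimes Y)$. If $i=1$ and $d>1$, assume $m=1$. Then $\rho\bmod\varpi^m$ lies on $\{\kappa\in B\cap W:\kappa_j=n\}$.
\end{theorem}
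\begin{proof}
The cohomology group is killed by $p$, so $A=\cO'/\varpi^m$ is an $\F$-algebra. By Proposition \ref{ring}, the lift $\rho_A=\rho\bmod\varpi^m$ lies on $B\cap W$.

Let $I_j$ be $[n,n+5]$ or $[n-5,n]$, and take $\tau'$ and $V$ from Lemma \ref{translate}. Put $U=V^\vee\otimes_\F Y/p$. Then $I(\alpha,\beta)^\vee\otimes Y$ is a direct summand of $U\otimes\Sigma_j$. Now $V^\vee$ is a quotient of a lattice in $\sigma(\tau')^\vee$. Also, $Y/p$ is a quotient of a free module over the group ring of a finite quotient of $K_p^\vb$. So $U$ has the form required in Proposition \ref{shift}, and $\rho_{A,v}$ is $\tau'$-bounded. By Proposition \ref{local}, $\rho_A$ lies on $\{\kappa\in W:\kappa_j\in I_j\}$.

This holds for both choices of $I_j$. So both intervals meet $W_j$, which gives $n\in W_j$. Since $W_j\subset\{0,1\}$, one of the two intervals meets $W_j$ only in $n$. Thus $\rho_A$ lies on the two boxes $B\cap W$ and $\{\kappa\in W:\kappa_j=n\}$. They intersect, because $n$ is in the $j$th sides of both $B$ and $W$. By the last assertion of Proposition \ref{family}, $\rho_A$ lies on their intersection.
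\end{proof}

\begin{corollary}\label{elim}
If $\delta\in B$ and $\delta\notin W$, then $H^i(X_K,\delta^\vee\otimes Y)=0$ for all $i$.
\end{corollary}
\begin{proof}
Otherwise apply Theorem \ref{lgc} with $\alpha=\beta=\delta$ and $m=1$, for each $j$. This gives $\delta_j\in W_j$ for all $j$.
\end{proof}

\section{Breuil's lattice conjecture}\label{s:lat}

\subsection{Neighbouring lattices}
For a lattice $L\subset\sigma$, let $\cH(L)$ be the set of $\theta$-eigenclasses in $H^q(X_K,\sigma^\vee\otimes Y)$ that are integral on $L$. This is an $\cO'$-lattice in the eigenspace. The assignment reverses inclusions, and $\cH(aL)=a^{-1}\cH(L)$.

Let $\kappa$ and $\kappa'=\kappa\pm\be_j$ be adjacent weights in $B$. Define
\[z(\kappa,\kappa')=\begin{cases}
x_j(\rho)&\text{if $j\in\cK$ and }(\kappa_j,\kappa'_j)=(1,0),\\
y_j(\rho)&\text{if $j\in\cK$ and }(\kappa_j,\kappa'_j)=(0,1),\\
1&\text{if }B(\kappa,\kappa')\cap W=\emptyset,\\
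p&\text{if }B(\kappa,\kappa')\supset B\cap W.
\end{cases}\]
Exactly one of these cases holds, and $z(\kappa,\kappa')z(\kappa',\kappa)=p$.

\begin{proposition}\label{edge}
If $\sigma_\kappa\subset\sigma_{\kappa'}$ is saturated, then $\cH(\sigma_{\kappa'})=z(\kappa,\kappa')\cH(\sigma_\kappa)$.
\end{proposition}
\begin{proof}
Put $Q=\sigma_{\kappa'}/\sigma_\kappa$. It is killed by $p$, and there is an exact sequence
\[H^q(X_K,\sigma_{\kappa'}^\vee\otimes Y)_\m\longrightarrow H^q(X_K,\sigma_\kappa^\vee\otimes Y)_\m\longrightarrow H^q(X_K,Q^\vee\otimes Y)_\m.\]
Let $\phi'\in\cH(\sigma_\kappa)$, and let $m\geq0$ be minimal with $\varpi^m\phi'\in\cH(\sigma_{\kappa'})$. We claim that $\varpi^m$ divides $z(\kappa,\kappa')$. We may assume $m\geq1$.

If $T\in\T$ kills the third term of the sequence, then $\theta(T)\phi'=T\phi'$ lies in $\cH(\sigma_{\kappa'})$. So $\theta$ occurs modulo $\varpi^m$ in the third term. In particular that term is nonzero, and $\varpi^m\mid p$. By Corollary \ref{elim}, $B(\kappa,\kappa')$ meets $W$. This settles the last two cases in the definition of $z$.

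In the first two cases, let $I(\alpha,\beta)$ be the subquotient of $Q$ given by Lemma \ref{cut}. Then $\alpha_j=\beta_j=\kappa'_j$. The other constituents of $Q$ are not in $W$, so Corollary \ref{elim} gives an isomorphism of $\T$-modules
\[H^q(X_K,Q^\vee\otimes Y)_\m\cong H^q(X_K,I(\alpha,\beta)^\vee\otimes Y)_\m.\]
Since $q\geq d$, Theorem \ref{lgc} applies. It shows that $\rho\bmod\varpi^m$ lies on $\{\delta\in B\cap W:\delta_j=\kappa'_j\}$. By Proposition \ref{ring}, the ideal of this locus is $(p,x_j)$ if $\kappa'_j=0$, and $(p,y_j)$ if $\kappa'_j=1$. This proves the claim. Hence
\[z(\kappa,\kappa')\cH(\sigma_\kappa)\subset\cH(\sigma_{\kappa'}).\]

The same argument for the saturated inclusion $p\sigma_{\kappa'}\subset\sigma_\kappa$ gives
\[z(\kappa',\kappa)\,p^{-1}\cH(\sigma_{\kappa'})\subset\cH(\sigma_\kappa).\]
As $z(\kappa,\kappa')z(\kappa',\kappa)=p$, this is the reverse inclusion.
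\end{proof}

\subsection{Proof of the conjecture}
Let $\kappa^\circ$ be the unique weight in $B\cap W$ with $\kappa^\circ_j=0$ for all $j\in\cK$. Fix $\sigma_{\kappa^\circ}$, and scale each $\sigma_\kappa$ so that $\sigma_{\kappa^\circ}\subset\sigma_\kappa$ is saturated. Put
\[z_\kappa=\prod_{j\in\cK,\ \kappa_j\geq1}y_j(\rho).\]

\begin{theorem}\label{main}
Under the hypotheses of Theorem \ref{intro-main}, we have $\cH(\sigma_\kappa)=z_\kappa\cH(\sigma_{\kappa^\circ})$ for all $\kappa\in B$. The lattice $\sigma^\circ(\phi)$ is homothetic to $\sum_{\kappa\in B}z_\kappa\sigma_\kappa$.
\end{theorem}
\begin{proof}
Choose a shortest path from $\kappa^\circ$ to $\kappa$, and let $\delta,\delta'$ be consecutive weights on it. By Proposition \ref{lattices}(ii), our normalization makes $\sigma_\delta\subset\sigma_{\delta'}$ a saturated inclusion.

The step moves away from $\kappa^\circ$, so $\kappa^\circ\notin B(\delta,\delta')$. This excludes the first and the fourth case in the definition of $z(\delta,\delta')$. The second case occurs once for each $j\in\cK$ with $\kappa_j\geq1$. The first assertion now follows from Proposition \ref{edge}.

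Scale $\phi$ so that it lies in $\cH(\sigma_{\kappa^\circ})$ but not in $\varpi\cH(\sigma_{\kappa^\circ})$. Then $\phi$ is integral on $a\sigma_\kappa$ if and only if $a\in z_\kappa\cO'$. Hence $\sigma^\circ(\phi)$ contains $\sum z_\kappa\sigma_\kappa$.

Conversely, suppose that $\phi$ is integral on $L$. By Proposition \ref{lattices}(i) we can write $L=\sum a_\kappa\sigma_\kappa$. Then $\phi$ is integral on each summand, so $a_\kappa\in z_\kappa\cO'$. Thus $L\subset\sum z_\kappa\sigma_\kappa$.
\end{proof}

Let $K^\vb$ be the part of $K$ away from $\vb$. With $K'$ running over the open subgroups of $K_\vb$, put
\[\wt H^q_\m=\varprojlim_n\varinjlim_{K'}H^q(X_{K^\vb K'},Y/p^n)_\m.\]

\begin{corollary}\label{completed}
Keep the hypotheses of Theorem \ref{intro-main}. Suppose that $H^i(X_{K^\vb K'},Y/\varpi)_\m=0$ for all $K'$ and all $i<q$; this holds if $F$ is imaginary quadratic and $q=1$. Then, for every $K_\vb$-equivariant embedding of $\sigma$ in the $\theta$-eigenspace of $\wt H^q_\m[1/p]$, the lattice $\sigma\cap\wt H^q_\m$ is homothetic to $\sum_\kappa z_\kappa\sigma_\kappa$.
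\end{corollary}
\begin{proof}
The vanishing shows that $\wt H^q_\m$ is torsion free. The Hochschild--Serre spectral sequence gives
\[H^q(X_K,L^\vee\otimes Y)_\m=\Hom_{K_\vb}(L,\wt H^q_\m),\]
naturally in $L$. So an embedding is the same thing as a nonzero eigenclass $\phi$, and $\sigma^\circ(\phi)=\sigma\cap\wt H^q_\m$.
\end{proof}

For general $F$, the vanishing needed for $q=d$ is part of the conjecture of Calegari and Geraghty \cite{CG}.

\begin{remark}
The argument of this section also applies to the definite unitary groups of \cite{Chan}. There, automorphic forms are exact in the coefficients. Moreover $I(\alpha,\beta)$ is a quotient of a lattice in a tame type whose $j$th side is $\{n,n+1\}$, and also of one whose $j$th side is $\{n-1,n\}$. So Theorem \ref{lgc} follows from classical local--global compatibility. One obtains the lattice formula of \cite{Chan} for every absolutely irreducible $\overline r$ and every sufficiently small tame level, with no Taylor--Wiles hypothesis.
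\end{remark}

\end{document}
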